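\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathbf A}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\Sph}{\mathbf S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tors}{\mathrm{tors}}

\title{Zariski neighbourhoods with torsion free cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

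\begin{document}

\maketitle

\begin{abstract}
We prove that every point of a smooth complex algebraic variety has arbitrarily small affine Zariski neighbourhoods whose integral singular cohomology is torsion free, in all degrees and at all primes. By the norm residue theorem this was known in the limit over all neighbourhoods. We reach it at a finite stage by killing torsion classes with complements of discriminants which approximate the spaces of the spectrum of complex cobordism.
\end{abstract}

\tableofcontents

\section*{Introduction}

For $X$ a smooth complex variety let $\cH^q(\Z)$ be the Zariski sheaf associated with $U\mapsto H^q(U,\Z)$. Bloch \cite[Lecture 5]{Bl} and Bloch--Srinivas \cite{BlS} saw that the surjectivity of the Galois symbol forbids torsion in these sheaves. Barbieri-Viale \cite{BV} deduced from Kato's conjecture that all the $\cH^q(\Z)$ are torsion free, and so are the Deligne--Beilinson sheaves $\cH^{q+1}(\Z(q)_{\cD})$. That conjecture is now the norm residue theorem of Rost and Voevodsky \cite{Vo}. The torsion freeness of $\cH^q(\Z)$ has since become the basis of the work of Colliot-Th\'el\`ene--Voisin on the integral Hodge conjecture \cite[Th\'eor\`eme 3.1]{CV}; see \cite{Be} for a recent refinement. (The other subject of \cite{BV} is Bloch's conjecture for surfaces with $p_g=0$. A proof is given in the preprint \cite{OA}; we shall not use it.)

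These are statements about stalks: a given torsion class dies on some smaller open set. But shrinking an open set also creates torsion, as one sees by removing a conic from the projective plane. The divisors supplied by the norm residue theorem have arbitrary singularities, and nothing is said about the cohomology of their complements. So the process of killing torsion might never end. We show that it can be made to end (Theorem~\ref{main}):

\begin{quote}
\emph{The affine open subsets $U\subset X$ for which $H^*(U,\Z)$ is torsion free form a basis of the Zariski topology of $X$.}
\end{quote}

The torsion freeness of the sheaves $\cH^q(\Z)$ is the limit of this statement. It may also be compared with Artin's basis of $K(\pi,1)$ neighbourhoods, and with the basic lemma of Beilinson and Nori, which produces free \emph{relative} cohomology groups.

The idea is to kill a torsion class on $U$ by passing to an open subset $\Omega\subset U\times\A^M$ which, in low degrees, is a fibration over $U$ whose fibre has torsion free homology. A general section of $\Omega$ is then an open subset of $U$ whose cohomology we control. Three things are needed. First, a stable cohomotopy class on an affine variety must be represented by a single framed cycle (see \S1). Garkusha and Panin \cite{GP1} give such cycles locally, and we patch them. Second, the cycle is used to twist a space of nowhere vanishing sections of a vector bundle (see \S2). The obvious choices lead to iterated loop spaces of spheres, which are full of torsion. We work instead over a Grassmannian, with a bundle chosen so that the sphere spectrum is replaced by $MU$, and apply Wilson's theorem \cite{W}. Third, a torsion class must be lifted to cohomotopy. The obstructions have larger coniveau and are killed by induction (see \S3). In \S4 we return to Deligne--Beilinson cohomology.

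We use the norm residue theorem and do not reprove it. Singular varieties are not treated.

\section*{Notations}

Varieties are defined over $\C$. We write $H^*(X,\Lambda)$ for singular cohomology, with $\Lambda=\Z$ if no coefficients are shown, and $H^{a,b}(X,\Lambda)$ for motivic cohomology. For $X$ smooth the latter vanishes if $a>2b$ or $a-b>\dim X$. We use the norm residue theorem in the form
\begin{equation}\label{BL}
H^{a,b}(X,\Z/m)\cong H^a(X,\Z/m)\qquad(X\text{ smooth},\ a\le b).
\end{equation}
The motivic sphere spectrum is $\Sph$, the theory it represents is $\Sph^{a,b}(X)$, and $T=\A^1/(\A^1-0)$. For a presheaf $F$ we put $\Sing F(X)=F(X\times\Delta^\bullet)$, where $\Delta^j$ is the algebraic simplex. The zero scheme of $s$ is $Z(s)$.

\section{Framed cycles on affine varieties}

Fix $k\ge0$ and $c\ge1$. For $N\ge0$ let $A=\Gm^k\times\A^N$, with coordinates $z_j,x_i$, and put
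$$n=k+N,\qquad r=n+c.$$
Let $X$ be an affine $\C$-scheme and $P=\cO(X\times A)$. A \emph{framed cycle} on $X$ is a pair $y=(s,W)$, where $s\in P^r$ and $W$ is an open and closed subscheme of $Z(s)$ which is finite over $X$. We shall often use the following consequence of Nakayama's lemma: if $I$ is the ideal of $W$ and $s'\equiv s\bmod I^2$, then $(s',W)$ is also a framed cycle.

Framed cycles form a Zariski sheaf $\cF_N$. Let $\cF$ be the union of the $\cF_N$, where we pass to $\cF_{N+1}$ by adding $x_{N+1}$ both as a variable and as an equation. For $X$ smooth, $y$ together with the map $z$ is a framed correspondence in the sense of Voevodsky. So it has a class
$$\cl(y):\Sigma^\infty X_+\to\Sigma^\infty(\Gm^k)_+\wedge T^c$$
in the stable motivic homotopy category, which is additive for disjoint unions of supports \cite{GP1}.

Give the monomial $z^ax^b$ the degree $\sum|a_j|+\sum b_i$, and let $P_m\subset P$ be the $\cO(X)$-module spanned by the monomials of degree $<m$. Call $S\in P^r$ \emph{monic} of degree $m$ if
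$$S\in(z_1^m+z_1^{-m},\dots,z_k^m+z_k^{-m},x_1^m,\dots,x_N^m,0,\dots,0)+P_m^r .$$
Modulo $S$, a monomial with an exponent of absolute value $>m$ is a combination of monomials of smaller degree. So $Z(S)$ is finite over $X$.

\begin{lemma}\label{general}
Let $X$ be affine of finite type and of dimension $D<n$. There is a constant $\ell_0$, depending only on $D$, $n$ and $c$, such that the following holds for any $\ell$ and all $m$ large in terms of $\ell,D,n,c$. Let $W\subset X\times A$ be a closed subscheme with ideal $I$, finite over $X$, with fibres of length $\le\ell$.
\begin{description}
\item[{\it i)}] The map $P_m\to P/I^4$ is onto.
\item[{\it ii)}] Suppose that $W$ is open and closed in $Z(S_0)$, with $S_0$ monic of degree $m$. Let $J\subset\cO(X)$ be an ideal and let $B\subset X\times A$ be closed and finite over $X$. There is $S\in S_0+J(P_m\cap I^4)^r$ such that, over $X-Z(J)$, the residual scheme $Z(S)-W$ misses $B$ and has fibres of length $\le\ell_0$. One can also make it empty over a given closed point of $X-Z(J)$.
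\end{description}
\end{lemma}

\begin{proof}
We may check {\it i)} over a closed point of $X$. There $P/I^4$ becomes a quotient of $\cO(A)$ of bounded dimension. The images of the spans of the monomials of degree $\le j$ increase strictly with $j$ until they fill it.

For {\it ii)}, let $\Theta_\nu$ be the closed set of $\nu$-jets $S$ at a point of $A$ for which $(S)+\mathfrak m^{\nu+1}$ has colength $>\nu$. A germ whose jet is not in $\Theta_\nu$ has colength $\le\nu$; in particular $\Theta_{\nu+1}$ maps into $\Theta_\nu$. Any $\nu$-jet extends to a germ of finite colength, by adding the $(\nu+1)$-st powers of local coordinates to its first $n$ components. So for large $\nu'$ the set $\Theta_{\nu'}$ does not contain the preimage of any component of $\Theta_\nu$. Hence the codimension of $\Theta_\nu$ tends to infinity (this is Tougeron's argument). Fix $\nu$ making it larger than $D+n$, and put $\ell_0=D\nu$.

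Let $V$ be a finite dimensional vector space generating the module $J(P_m\cap I^4)^r$. For $x\notin Z(J)$ and $D+1$ distinct points of $A-W_x$, the space $V$ maps onto the product of the spaces of $\nu$-jets at these points. Indeed we can apply {\it i)} to the union of $W$ with suitable fat points. Now take $S$ general in $S_0+V$ and count dimensions. Off $W$ and over $X-Z(J)$, no jet of $S$ lies in $\Theta_\nu$; no fibre contains $D+1$ zeros, as $r(D+1)>D+n(D+1)$; and there is no zero on $B$ or on a given fibre, as $r>n>D$.
\end{proof}

The next lemma produces a cycle that plays the role of $y_1-y_2+y_3$. Its proof by residual intersections is in the spirit of the subtraction principles for Euler class groups \cite{BhS}.

\begin{lemma}\label{subtract}
Let $X$ be affine of finite type, let $X_1,X_2$ be closed subschemes, and let $y_1,y_2,y_3\in\cF(X)$. Suppose that $y_1=y_2$ on $X_1$ and $y_3=y_2$ on $X_2$. Then there is $y\in\cF(X)$ with $y=y_3$ on $X_1$ and $y=y_1$ on $X_2$.
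\end{lemma}

\begin{proof}
Work in $\cF_N$ with $N>\dim X$. Write $y_i=(s_i,W_i)$, and let $I_i$ and $J_i$ be the ideals of $W_i$ and $X_i$. Choose $e_i\in P$ which is idempotent modulo $s_i$ and has $I_i=(s_i,e_i)$. Changing $e_i$ by an element of $(s_i)$, we arrange that $e_1\equiv e_2\bmod J_1$ and $e_3\equiv e_2\bmod J_2$. We shall apply Lemma~\ref{general} only to unions of at most two schemes, each of which is a $W_i$ or has fibres of length $\le\ell_0$. So one large $m$ serves throughout. All the systems $S,S_1,S_3,S_4$ below are monic of degree $m$.

Choose $S\equiv s_2\bmod I_2^4$ with $Z(S)=W_2\sqcup R$, where $R$ misses $W_1$ and has fibres of length $\le\ell_0$. Write $S=s_2+Q(s_2,e_2)$, where $Q$ is an $r$-tuple of quartic forms with coefficients in $P$. The difference $s_1+Q(s_1,e_1)-S$ lies in $J_1P^r$. By Lemma~\ref{general}\,{\it i)} we find
$$S_1\in S+J_1(P_m\cap I_R^4)^r,\qquad S_1=s_1+Q_1(s_1,e_1),\qquad Q_1\equiv Q\bmod J_1 .$$
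Then $Z(S_1)=W_1\sqcup R\sqcup R_1$, and $R_1$ is empty over $X_1$. In the same way we find
$$S_3\in S+J_2P_m^r,\qquad S_3=s_3+Q_3(s_3,e_3),\qquad Q_3\equiv Q\bmod J_2 .$$
Then $Z(S_3)=W_3\sqcup R_3$, and $R_3=R$ over $X_2$. By Lemma~\ref{general}\,{\it ii)}, applied with $J=J_1$ and then with $J=J_2$, we may assume that $R_1$ and $R_3$ are disjoint and have fibres of length $\le\ell_0$.

Since $I_R\subset I_{R_3}+J_2P$, the entries of $S_1-S$ lie in $J_1J_2P+I_{R_3}^2$. Since $J_1P+I_{R_1}=P$, the entries of $S_3-S$ lie in $J_1J_2P+I_{R_1}^2$. So there is
$$S_4\in S_1+S_3-S+J_1J_2P_m^r$$
with $S_4\equiv S_3\bmod I_{R_3}^2$ and $S_4\equiv S_1\bmod I_{R_1}^2$. Write $Z(S_4)=R_1\sqcup R_3\sqcup W$. Over $X_1$ we have $S_4=S_3$ and $W=W_3$. Over $X_2$ we have $S_4=S_1$ and $W=W_1$.

It remains to correct the equations. Put $s_0=s_1-s_2+s_3$, $e_0=e_1-e_2+e_3$ and $Q_0=Q_1-Q+Q_3$. Compute modulo $J_1\cap J_2$, in the local ring at a point of $W$. We have $S_4=s_0+Q_0(s_0,e_0)$, because this holds modulo $J_1$ and modulo $J_2$. Also $e_0$ lies in both $(s_0)+J_1P$ and $(s_0)+J_2P$, so $e_0^2\in(s_0)$. As $Q_0$ is quartic, $S_4\equiv s_0\bmod(s_0)^2$, whence $(s_0)=(S_4)$. It follows that the entries of $S_4-s_0$ lie in $I_W^2+(J_1\cap J_2)P$. So there is $s\equiv S_4\bmod I_W^2$ with $s\equiv s_0\bmod J_1\cap J_2$, and we take $y=(s,W)$.
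\end{proof}

\begin{prop}\label{descent}
Put $K=\Sing\cF$. If a smooth affine $X$ is covered by two principal open subsets $X_f$ and $X_g$, then $K(X)$ is the homotopy fibre product of $K(X_f)$ and $K(X_g)$ over $K(X_{fg})$.
\end{prop}

\begin{proof}
\emph{$K(X)$ is a Kan complex.} We follow Moore's argument for simplicial groups. Identify $\Delta^j$ with $\A^j$ so that the faces of a given horn $\Lambda$ are the coordinate hyperplanes $H_i$. Let $p_i$ be the coordinate projection onto $H_i$, and let $b_i\in\cF(X\times H_i)$ be compatible. Suppose that $y$ agrees with $b_1,\dots,b_{i-1}$. Apply Lemma~\ref{subtract} to $(y,p_i^*y,p_i^*b_i)$, with the closed subschemes given by $H_i$ and $H_1\cup\dots\cup H_{i-1}$. The result agrees with $b_1,\dots,b_i$.

\emph{Evaluation at $0$ and $1$ is a Kan fibration $K(X\times\A^1)\to K(X)^2$.} Suppose given a horn in the source and compatible simplices $a(w),b(w)$ in the target, where $w\in\A^j$. Fill the horn by $y(w,t)$. Apply the lemma to $(y(w,t),\,y(tw,1),\,b(tw))$, with the closed subschemes $\{t=1\}$ and $\{w\in\Lambda\}\cup\{t=0\}$. This corrects $y$ at $t=1$ and does not change it on the horn or at $t=0$. Correct it at $t=0$ in the same way.

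Since $K(X\times\A^1)\simeq K(X)$ for every $X$, the homotopy fibre product is the Kan complex $K'$ whose $j$-simplices are the triples $(a,b,H)$ with
$$a\in\cF(X_f\times\Delta^j),\quad b\in\cF(X_g\times\Delta^j),\quad H\in\cF(X_{fg}\times\Delta^j\times\A^1),$$
where $H(0)=a$ and $H(1)=b$ over $X_{fg}$.

\emph{For large $M$, the cycle $H(g^Mt)$ extends over $X_f$, with value $a$ where $gt=0$.} This is Quillen's dilation trick. Let $B_2=\cO(X_f\times\Delta^j)$, $B_1=B_2[1/g][t]$ and $B=B_2\oplus tB_1$. The ring $B$ is the colimit of copies of $B_2[t]$ under $t\mapsto gt$. So it is enough to glue $a$ and $H$ to a framed cycle over $B$, since this will descend to a finite stage. The equations glue to a system $s$. The ring of $Z(s)$ maps onto the fibre product of its base changes to $B_1$ and $B_2$, taken over its base change to $B_2[1/g]$. The kernel has square zero. So the two idempotents defining the supports glue as well. For finiteness, let $\zeta$ be one of $x_i,z_j^{\pm1}$, and let $p\in B_2[\zeta]$ be monic and vanish on the support of $a$. On the support of $H$ we have $p=th$ with $h$ integral over $B_1$, say $h^l+\beta_1h^{l-1}+\dots+\beta_l=0$. Then $p^l+t\beta_1p^{l-1}+\dots+t^l\beta_l$ is monic over $B$ and vanishes on both supports. So it is nilpotent on the glued support, which is therefore finite.

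Now let $(a,b,H)$ be a simplex of $K'$ whose boundary comes from $K(X)$. Choose $u\in(g^M)$ with $1-u\in(f^M)$, for $M$ large. By the preceding step, applied at $t=0$ and at $t=1$, the cycle $H(u)$ extends to a cycle $y$ on $X\times\Delta^j$ with the given boundary. Moreover
$$\bigl(H(\tau u),\ H(1-\tau(1-u)),\ H(\tau u+(1-\tau)t)\bigr),\qquad\tau\in\A^1,$$
is a homotopy from $(a,b,H)$ to the image of $y$, constant on the boundary. Hence $K(X)\to K'$ is a weak equivalence.
\end{proof}

\begin{thm}\label{represent}
Let $U$ be smooth and affine. Every map $\Sigma^\infty U_+\to\Sigma^\infty(\Gm^k)_+\wedge T^c$ is the class of a framed cycle on $U$.
\end{thm}

\begin{proof}
Let $\cX=\Omega^\infty\Sigma^\infty((\Gm^k)_+\wedge T^c)$. An element of Voevodsky's $\Fr_N(X)$ consists of a closed subset $W\subset X\times\A^N$ finite over $X$ and, on the henselization along $W$, a system $\varphi$ of $N+c$ functions with zero set $W$ and a system $g$ of $k$ units. Let $\Fr$ be the colimit over $N$. Since $c\ge1$, the map $\Sing\Fr\to\cX$ is a Nisnevich local equivalence \cite[Theorem 4.1]{GP1}.

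We first pass to the Zariski topology. For $i\ge1$, the presheaf $\pi_i(\Sing\Fr,\emptyset)$ is a homotopy invariant stable presheaf of abelian groups with framed transfers \cite{GP1}. By \cite{GP2} the same holds for its Nisnevich sheaf, and the sections of any such presheaf over a local ring of a smooth variety inject into those over the function field. Apply this to the kernel and cokernel of the sheafification map: both vanish on local rings. Next, the Nisnevich homotopy sheaves of $\cX$ are strictly homotopy invariant, so they have no higher cohomology on such local rings, and $\pi_0$ is trivial. Therefore the component of $\emptyset$ in $\Sing\Fr$ maps to $\cX$ by a \emph{Zariski} local equivalence. In particular $(L_{\rm Zar}\Sing\Fr)(U)\to\cX(U)$ is onto on $\pi_0$.

We now replace henselian equations by polynomials. For $(W,\varphi,g)\in\Fr_N(X)$, let $\cO^h$ be the henselization of $X\times A$ along the graph of $g|_W$, and put $\psi=(z-g,\varphi)$. Let $\cE_N(X)$ consist of the elements of $\Fr_N(X)$ together with $s\in P^r$ and an $r$-tuple $Q$ of quadratic forms over $\cO^h$ such that $s=\psi+Q(\psi)$. In the colimit we get maps $\Fr\leftarrow\cE\to\cF$.

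For $X$ affine, $\Sing\cE(X)\to\Sing\Fr(X)$ is a trivial Kan fibration. Indeed $\cO^h$ is flat over $\Delta^j$. So compatible pairs $(s,Q)$ on the faces glue over $\partial\Delta^j=Z(\delta)$, and lift to a pair with $s-\psi-Q(\psi)=\delta h$. As $P\to\cO^h/(\psi)^2$ is onto, we can write $h=h'+Q'(\psi)$ with $h'\in P^r$. Then $(s-\delta h',Q+\delta Q')$ is the required filling.

The composite $\cE\to\cF\to\Fr$ is $\A^1$-homotopic to $\cE\to\Fr$ followed by suspension in the $k$ variables $z$. To see this, scale $Q$ to zero; then use the equations $(z-\tau g,\varphi)$ with the units $z+(1-\tau)g$; finally deform $z+g$ linearly to $g$. Suspension induces a self-equivalence of $\cX$. We conclude that $(L_{\rm Zar}\Sing\cF)(U)\to\cX(U)$ is onto on $\pi_0$. By Proposition~\ref{descent} and \cite[Theorem 3.3.4]{AHW}, its source is $\Sing\cF(U)$.
\end{proof}

\section{Discriminants and complex cobordism}

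We need a form with parameters of the comparison between algebraic and continuous nowhere vanishing sections. The method is that of Vassiliev \cite{Va}, Mostovoy \cite{Mo} and Aumonier \cite{Au}.

Let $G$ be a compact semialgebraic set of real dimension $2n\ge6$, and $E$ a semialgebraic complex vector bundle on $G$ of rank $r>n$. Let $B$ be a connected semialgebraic manifold, and $W\subset B\times G$ a closed semialgebraic subset with finite fibres $W_b$. Let $V$ be a finite dimensional real vector space, and $s(b,v)$ a continuous semialgebraic family of sections of $E$, affine linear in $v\in V$. Call the family \emph{$\kappa$-interpolating} if
\begin{description}
\item[{\it a)}] the set $R=\{(b,v,p):p\notin W_b,\ s(b,v)(p)=0\}$ is closed in $B\times V\times G$;
\item[{\it b)}] for every $b$ and any $j\le\kappa$ distinct points $p_i\in G-W_b$, the evaluation map $V\to\bigoplus E_{p_i}$ is onto.
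\end{description}
Let $\Omega\subset B\times V$ be the complement of the image of $R$, and $\pi:\Omega\to B$ the projection.

\begin{lemma}\label{constant}
Suppose that $\kappa$ is large in terms of $n$.
\begin{description}
\item[{\it i)}] If $B'\subset B$ is open and homeomorphic to a Euclidean space, and $b\in B'$, then $H_q(\pi^{-1}b)\to H_q(\pi^{-1}B')$ is bijective for $q\le n$.
\item[{\it ii)}] If $W_b$ is empty, the map from $\pi^{-1}b$ to the space $\Gamma^\circ$ of continuous nowhere vanishing sections of $E$ is bijective on $H_q$ for $q\le n$.
\end{description}
\end{lemma}

\begin{proof}
Put $e=\dim V$. We claim that $R^i\pi_!\Z$ is locally constant for $i\ge e-n$. Let $\rho_j:R_j\to B\times V$ parametrize the unordered $j$-tuples of distinct points in the fibres of $R$. For $j\le\kappa$, the space $R_j$ is an oriented affine bundle of rank $e-2rj$ over the family of configuration spaces $C_j(G-W_b)$. In particular the sections with at least $j$ zeros off $W_b$ have codimension $\ge2j$ in $V$.

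The sheaves $\cS_j=\rho_{j!}({\rm sign})$, with $\cS_0=\Z$, form the alternating \v Cech complex of $R\to B\times V$. Truncate it after $j=2n$. The truncated complex resolves the extension by zero of $\Z_\Omega$, except where there are more than $2n$ zeros. So the error has fibrewise compactly supported cohomology only in degrees $\le2n+e-2(2n+1)$. Next, $\cS_j$ differs from $R\rho_{j!}({\rm sign})$ only where there are infinitely many zeros. This error occurs in total degrees $\le j+2nj+e-2\kappa$, which is $\le e-2n$ for large $\kappa$.

The direct image on $B$ of $R\rho_{j!}({\rm sign})$ contributes the groups $H^h_c(C_j(G-W_b),{\rm sign})$ in total degree $j+h+e-2rj$. The complement of $C_j(G-W_b)$ in $C_j(G)$ has dimension $\le2n(j-1)$. So these groups form a constant sheaf unless $j\ge1$ and $h\le2n(j-1)+1$, and in that case the total degree is $\le e-2n$. The spectral sequence of the truncated complex now proves the claim.

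Assertion {\it i)} follows from the Leray spectral sequence with compact supports and Poincar\'e duality on $\pi^{-1}b$ and $\pi^{-1}B'$. The isomorphism so obtained is induced by the inclusion, because a compact cycle in $\pi^{-1}b$ stays in $\Omega$ when $b$ is moved slightly.

For {\it ii)}, let $V'$ be a finite dimensional space of semialgebraic sections which contains all the $s(b,v)$. Apply {\it i)} to the family $s(b,v)+v'$ over the base $V'$. It shows that $\pi^{-1}b\to V'\cap\Gamma^\circ$ is bijective on $H_q$ for $q\le n$. By the Stone--Weierstrass theorem the union of the $V'$ is dense in the Banach space of sections. As $\Gamma^\circ$ is open there, its homology is the colimit of the homology of the $V'\cap\Gamma^\circ$.
\end{proof}

We return to the notation of \S1, with $N=h^2$ and $h\ge3$. Identify $\A^N$ with the big cell of the Grassmannian $\Gr=\Gr(h,2h)$, and $\Gm$ with the smooth locus of a nodal cubic $C$. Then $A$ is open in the projective variety
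$$G=C^k\times\Gr$$
of dimension $n$. Let $L$ be very ample on $G$. For a vector bundle $E$ on $G$, let $\Gamma(S^E)$ be the space of sections of its fibrewise one point compactification.

\begin{lemma}\label{wilson}
There is an algebraic vector bundle $E_0$ of rank $r=n+c$ on $G$ with the following property. If $E=E_0\otimes L^m$ with $m$ sufficiently divisible, then $\Gamma(S^E)$ is simply connected, and its loop space has finitely generated free homology in degrees $\le h$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the tangent bundle of $\Gr$ and $\gamma$ the tautological bundle of rank $h$. For large $m'$, the bundle $(\Theta\oplus\gamma)(m')$ is globally generated of rank $\dim\Gr+h$. So it has a trivial subbundle of rank $h$. Let $E_0$ be the sum of $\cO^{k+c}$ and the pull-back of the quotient.

In topological $K$-theory, $\cO(1)-1$ and $L-1$ are nilpotent. Hence $\cO(m')-1$ and $L^m-1$ are divisible by any given integer when $m'$ and $m$ are sufficiently divisible. The reduced group $J(G)$ is finite \cite{At}. So for such $m'$ and $m$ the bundle $E$ is stably fibre homotopy equivalent to $\Theta+\gamma-h+k+c$. By Atiyah duality \cite{At}, the spectrum of stable sections of $S^E$ is then
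$$\mathbf E=D(C^k_+)\wedge S^{2k+2c}\wedge\Gr^{\gamma-h}.$$
The Thom spectrum $\Gr^{\gamma-h}$ maps to $MU$ by a $2h$-connected map. Since $C\simeq S^1\vee S^2$, the product of the first two factors is a finite wedge of spheres of dimensions $\ge2c\ge2$. By Freudenthal's theorem, $\Gamma(S^E)\to\Omega^\infty\mathbf E$ is $2n$-connected.

Thus $\Gamma(S^E)$ is simply connected, and in degrees $\le h$ its loop space has the homology of a finite product of spaces $\Omega^\infty\Sigma^jMU$ with $j\ge1$. These spaces are of finite type, and their integral homology is torsion free by Wilson's theorem \cite{W}.
\end{proof}

\begin{prop}\label{move}
Let $U$ be smooth, connected and affine of dimension $d$, and let $\Xi\subset U$ be finite. Let $\xi\in\Sph^{a,b}(U)$ with $b<a\le2b$, and denote its images by $\alpha\in H^{a,b}(U,\Z)$ and $\alpha_B\in H^a(U)$. There are a nonempty affine open subset $U'\subset U$ containing $\Xi$, a topological fibration $F\to Y\to U$ and a map $U'\to Y$ over $U$ such that:
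\begin{description}
\item[{\it i)}] $\alpha$ vanishes on $U'$;
\item[{\it ii)}] $H_j(U')\to H_j(Y)$ is bijective for $j<d$;
\item[{\it iii)}] $F$ is connected and has finitely generated free homology in degrees $\le d$;
\item[{\it iv)}] up to fibre homotopy, $Y$ is pulled back from an $(a-1)$-connected space $Y_0$, and the image of $H^a(Y_0)$ in $H^a(U)$ is $\Z\alpha_B$.
\end{description}
\end{prop}

\begin{proof}
\emph{The cycle.} Put $c=a-b$ and $k=2b-a$. Stably, $\Gm^{\wedge k}$ is a summand of $(\Gm^k)_+$, so we may regard $\xi$ as a map to $(\Gm^k)_+\wedge T^c$. By Theorem~\ref{represent}, $-\xi$ is the class of a framed cycle. We take it in $\cF_N$ with $N=h^2$ and $h\ge d+3$. By Lemma~\ref{general} we may replace its equations by a monic system $s_0$, in such a way that the residual scheme $W$ is empty over some point $x_0\in U$. The whole of $Z(s_0)$ has class zero, because the last equation can be deformed linearly to $1$ among monic systems. Hence $(s_0,W)$ has class $\xi$.

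\emph{The discriminant.} Take $E$ as in Lemma~\ref{wilson}, and trivialize it on $A$. This is possible because vector bundles on $\A^N$ and line bundles on $A$ are trivial. Being finite over $U$, the scheme $W$ is closed in $U\times G$; let $\mathcal I$ be its ideal sheaf. Fix $\kappa$ as in Lemma~\ref{constant}, and take $m$ large as well as divisible. By Serre's theorems, $E$ has a section $\tilde s$ on $U\times G$ with $\tilde s\equiv s_0\bmod\mathcal I^2$. Also, a finite dimensional space $V$ generating the $\cO(U)$-module $H^0(U\times G,\mathcal I^2E)$ takes arbitrary values at any $\kappa$ points of any $G-W_x$. The scheme $W\times V$ is open and closed in the zero scheme of $s=\tilde s+v$. So the family $s$ is $\kappa$-interpolating, and it defines a Zariski open subset $\Omega\subset U\times V$.

\emph{The class $\alpha$ dies on $\Omega$.} Pulling back the class of $0\in\A^r$ by $s_0$ gives an element of $H^{2r,r}_W(U\times A,\Z)$, hence a map $M(U)\otimes M^c(A)\to\Z(r)[2r]$. Under Poincar\'e duality for $A$, this is the map $M(U)\to M(\Gm^k)(c)[2c]$ induced by $\xi$. Let $\epsilon\in H^{2r,r}(U\times G,\Z)$ be its composite with $M(G)\to M^c(A)$; for singular varieties we use Voevodsky's motives, that is, cdh motivic cohomology. The unit $z$ is a map $\Z[1]\to M^c(\Gm)$. It lifts to $M(C)$, because the orders of $z$ at the two branches of the node cancel. Together with the fundamental class of $\Gr$, these lifts give a map $\Z(N)[2N+k]\to M(G)$, and the slant product of $\epsilon$ with this map is $\pm\alpha$.

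On $\Omega\times G$ the section $s$ vanishes exactly along $W$, and it is linearly homotopic to $s_0$ near $W$. So $\epsilon$ becomes the Euler class of $E$, which comes from $G$. Therefore $\alpha|_\Omega$ comes from $H^{a,b}(\C,\Z)$, which is zero since $a>b$.

\emph{The topological model.} Let $O\subset(U-x_0)\times A$ be an open neighbourhood of $W$ on which $s_0$ has no other zeros. Let $\lambda:U\times G\to[0,1]$ be continuous, supported in $O$ and equal to $1$ on $W$. The Pontryagin--Thom collapse $s_0/\lambda$ defines a map
$$\theta:U\to{\rm Map}_c(A,S^{2r})\to\Gamma(S^E).$$
By Freudenthal's theorem and Atiyah duality, the middle space has a $2n$-connected map to $\Omega^\infty\Sigma^\infty(A_+\wedge S^{2c})$. The resulting map on $U$ is the Betti realization of $\xi$, so it factors through $\Omega^\infty\Sigma^\infty S^a$. Hence $\theta$ factors up to homotopy through the $(a+d+1)$-skeleton $Y_0$ of this space, provided that $h$ was taken large enough. The generator of $H^a(Y_0)=\Z$ pulls back to $\pm\alpha_B$.

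Let $Y_1\to U$ be the fibration whose fibre at $x$ is the space of paths in $\Gamma(S^E)$ from the zero section to $\theta(x)$. By Lemma~\ref{wilson}, both $Y_1$ and $Y=Y_1\times S^1$ satisfy {\it iii)} and {\it iv)}.

Since $s\equiv s_0\bmod\mathcal I^2$, there is a continuous $\lambda':\Omega\times G\to[0,1]$, equal to $1$ along $W$ and supported in the part of $O$ where $|s-s_0|\le|s_0|/2$. The path
$$0\leadsto s\leadsto s/\lambda'\leadsto s_0/\lambda'\leadsto s_0/\lambda,$$
in which each step is linear in the numerator or in the denominator, defines a map $\Omega\to Y_1$ over $U$. Over $x_0$ it is the map to $\Gamma^\circ$, followed by the map from $\Gamma^\circ$ to the space of paths from $0$ to $\infty$. The second map is $2n$-connected, again by Freudenthal's theorem. So by Lemma~\ref{constant}\,{\it ii)} we get a bijection on $H_q$, $q\le n$, over $x_0$. By Lemma~\ref{constant}\,{\it i)} and the connectedness of $U$, the same holds over every Euclidean open subset of $U$. The Mayer--Vietoris spectral sequence of a good cover gives $H_q(\Omega)\cong H_q(Y_1)$ for $q<n$. We also see that $\Omega\to U$ is onto.

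\emph{A general section.} Let $f_1,\dots,f_l$ define the complement of $\Omega$ in $U\times V$. Let $\Omega'\subset U\times V\times\A^l$ be the open subset $\sum t_if_i\ne0$. It is a bundle of affine spaces over $\Omega\times\Gm$, so it maps to $Y$ by a homology isomorphism in degrees $<n$. Embed $U$ in an affine space, and let $\sigma$ be a general affine linear map from that space to $V\times\A^l$. Then
$$U'=\{x\in U:(x,\sigma(x))\in\Omega'\}$$
is a principal open subset of $U$ containing $\Xi$. It is isomorphic to a general linear section, of dimension $d$, of the smooth variety $\Omega'$. By the Lefschetz theorem for quasi-projective varieties \cite[II.1.2]{GM}, the map $U'\to\Omega'$ is $d$-connected. This gives {\it ii)}, and {\it i)} holds because $U'\to U$ factors through $\Omega$.
\end{proof}

\section{Coniveau versus torsion}

Let $f_q\Sph$ be the slice tower of the sphere and $s_q\Sph$ its layers. Then $s_0\Sph=H\Z$, and for $q\ge1$
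\begin{equation}\label{slices}
s_q\Sph=\bigvee_{1\le j\le q}\Sigma^{2q-j,q}H\Lambda_{j,q},
\end{equation}
where the groups $\Lambda_{j,q}={\rm Ext}^{j,2q}_{MU_*MU}(MU_*,MU_*)$ are finite (see \cite{L2} and \cite[Theorem 2.12]{RSO}).

\begin{lemma}\label{converge}
If $U$ is smooth of dimension $d\ge1$ and $a\ge0$, the map $\Sph^{a,b}(U)\to(\Sph/f_{2d}\Sph)^{a,b}(U)$ is onto.
\end{lemma}

\begin{proof}
Let $K$ be a function field of transcendence degree $e$ over $\C$. Its motivic cohomology with finite coefficients vanishes in degrees $>e$. Indeed it is zero in degrees above the weight, and it is Galois cohomology otherwise, by (\ref{BL}). So by (\ref{slices}), $(s_q\Sph)^{u,w}(K)=0$ when $q\ge1$ and $u+q>e$. By Levine's convergence theorem \cite{L1}, the filtration induced on $(f_{2d}\Sph)^{u,w}(K)$ by the slice tower is finite. Hence this group vanishes when $u+2d>e$.

In the coniveau spectral sequence for $(f_{2d}\Sph)^{a+1,b}(U)$, the points of codimension $p\le d$ contribute such groups with $u=a+1-2p$ and $e=d-p$. They all vanish.
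\end{proof}

Fix $2\le i\le d$. Let $U$ be smooth, connected and affine of dimension $d$, with a finite subset $\Xi$, and suppose that $H^j(U)$ is torsion free for $j<i$. Call a nonempty affine open subset $U'\supset\Xi$ of $U$ \emph{admissible} if $H^j(U')$ is torsion free for $j<i$ and $H^i(U)_{\tors}\to H^i(U')_{\tors}$ is onto. An admissible subset of an admissible subset is admissible.

\begin{prop}\label{kill}
Let $\alpha\in H^{a,b}(U,\Lambda)$ with $a>b$, where $\Lambda$ is $\Z$ or a finite cyclic group. Suppose either that $a>i$, or that $a=i$, $\Lambda=\Z$ and $\alpha$ is torsion. Then $\alpha$ vanishes on some admissible open subset.
\end{prop}

\begin{proof}
We use descending induction on $c=a-b$. If $c>d$ or $a>2b$ then $\alpha=0$.

First let $\Lambda=\Z$. Suppose that $\alpha$ has been lifted to $(\Sph/f_q\Sph)^{a,b}(U)$, where $q\ge1$. By (\ref{slices}), the obstruction to lifting it one step further lies in
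$$\bigoplus_{1\le j\le q}H^{a+1+2q-j,\,b+q}(U,\Lambda_{j,q}).$$
In each summand the degree exceeds $i$, and the degree minus the weight exceeds $c$. By induction the obstruction vanishes on an admissible open subset. After finitely many such steps, Lemma~\ref{converge} lets us assume that $\alpha$ comes from $\Sph^{a,b}(U)$.

Apply Proposition~\ref{move}. We must show that $U'$ is admissible. By {\it ii)} and the universal coefficient theorem, $H^j(Y)$ and $H^j(U')$ have the same torsion for $j\le d$. Consider the Serre spectral sequence of $Y\to U$. Since $a\ge2$, the coefficients are constant by {\it iv)}. So by {\it iii)} we have $E_2^{p,q}=H^p(U)\otimes H^q(F)$ for $q\le d$, and this group is torsion free if $p<i$. By {\it iv)} and multiplicativity, the differentials $d_t$ with $t<a$ vanish on these terms, and $d_a$ maps $H^{a-1}(F)$ into $\Z\alpha_B$.

As $a\ge i$, the only term of total degree $\le i$ that can receive a nonzero differential is $E^{i,0}$. This happens only if $a=i$, and then the image is torsion. So for $p+q\le i$ and $p<i$ the group $E_\infty^{p,q}$ is a subgroup of a torsion free group, while $E_\infty^{i,0}$ is the quotient of $H^i(U)$ by a torsion subgroup. It follows that $H^j(Y)$ is torsion free for $j<i$, and that the torsion of $H^i(Y)$ comes from that of $H^i(U)$. Thus $U'$ is admissible.

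Now let $\Lambda$ be finite, so that $a>i$. The Bockstein of $\alpha$ lies in $H^{a+1,b}(U,\Z)$, and by induction it vanishes on an admissible open subset. There $\alpha$ is the reduction of an integral class, to which the first case applies.
\end{proof}

\begin{thm}\label{main}
Let $X$ be a smooth complex variety, $U_0\subset X$ an affine open subset and $\Xi\subset U_0$ a finite set. There is a dense affine open subset $U\subset U_0$ containing $\Xi$ such that $H^*(U,\Z)$ is torsion free.
\end{thm}

\begin{proof}
We may assume that $U_0$ is connected, of dimension $d$. For any affine open subset, $H^0$ and $H^1$ are torsion free and $H^j=0$ for $j>d$. Suppose that $U\supset\Xi$ has torsion free cohomology in degrees $<i$, where $2\le i\le d$, and let $\tau\in H^i(U)$ have finite order $m>1$. Then $\tau$ is the Bockstein of a class in $H^{i-1}(U,\Z/m)$. By (\ref{BL}) this class comes from $H^{i-1,i-1}(U,\Z/m)$. Its motivic Bockstein is a torsion class $\alpha\in H^{i,i-1}(U,\Z)$ which maps to $\tau$.

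By Proposition~\ref{kill}, $\tau$ vanishes on an admissible $U'\subset U$. So $H^i(U')_{\tors}$ is a proper quotient of the finite group $H^i(U)_{\tors}$. After finitely many steps $H^i$ is torsion free, and we pass to $i+1$.
\end{proof}

\begin{rmk}
There is no such statement for complete models of a function field, since the torsion subgroups of $H^2$ and $H^3$ are birational invariants of smooth complete varieties.
\end{rmk}

\section{Deligne--Beilinson cohomology of small open sets}

Several properties of the sheaves $\cH^q$ now hold for actual cohomology groups.

\begin{cor}
Every smooth complex variety has a basis of affine open subsets $U$ such that, for all $q$ and $m$:
\begin{description}
\item[{\it i)}] $H^q_{\text{\rm\'et}}(U,\Z/m)=H^q(U,\Z)/m$, so that the Betti numbers of $U$ are the same for all fields of coefficients;
\item[{\it ii)}] the sequence $0\to H^q(U,\Z)\to H^q(U,\C)\to H^q(U,\C^*)\to0$ is exact;
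\item[{\it iii)}] the Brauer group of $U$ is divisible;
\item[{\it iv)}] the Atiyah--Hirzebruch spectral sequences for the topological $K$-theory and the complex cobordism of $U$ degenerate.
\end{description}
\end{cor}

\begin{proof}
Take $U$ as in Theorem~\ref{main}. The universal coefficient theorem gives {\it i)} and {\it ii)}. The Brauer group is a quotient of $H^2(U,\Q/\Z)=H^2(U,\Z)\otimes\Q/\Z$. The differentials in {\it iv)} have torsion image.
\end{proof}

For such a $U$, let $F^{r,q}_{\Z}(U)=H^q(U,\Z(r))\cap F^rH^q(U,\C)$ be the integral part of the Hodge filtration. The associated sheaf is the `discrete part' studied in \cite[\S2]{BV}.

\begin{cor}\label{deligne}
Let $U$ be as in Theorem~\ref{main}. For all $q$ and $r$, the group $H^q(U,\Z(r)_{\cD})$ is the direct sum of a divisible group and the lattice $F^{r,q}_{\Z}(U)$, and
$$H^{q+1}(U,\Z(r)_{\cD})_{\tors}\cong\bigl(H^q(U,\Z(r))/F^{r,q}_{\Z}(U)\bigr)\otimes\Q/\Z .$$
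\end{cor}

\begin{proof}
Since $H^*(U,\Z)$ embeds in $H^*(U,\C)$, the long exact sequence of Deligne--Beilinson cohomology breaks into short ones
$$0\to H^q(U,\C)/\bigl(F^r+H^q(U,\Z(r))\bigr)\to H^{q+1}(U,\Z(r)_{\cD})\to F^{r,q+1}_{\Z}(U)\to0 .$$
The right-hand term is free. The left-hand term is divisible, and its torsion subgroup is the image of $H^q(U,\Q(r))$, which is the group stated.
\end{proof}

\begin{rmk}
The two torsion freeness statements of \cite{BV} thus behave differently. The one for $\cH^q(\Z)$ holds on a basis of open sets, by Theorem~\ref{main}. The one for $\cH^{q+1}(\Z(q)_{\cD})$ in general holds only in the limit. Indeed, let $X$ be smooth, complete and connected, with $H^q(X,\cO_X)\ne0$ for some $q\ge1$. Every nonempty open subset $U$ has ${\rm gr}^0_FH^q(U,\C)=H^q(X,\cO_X)$. So $H^q(U,\C)\ne F^q$, and the computation above shows that $H^{q+1}(U,\Z(q)_{\cD})$ contains $\Q/\Z$.
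\end{rmk}

\end{document}
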